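\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}\newcommand{\B}{\mathbb B}\newcommand{\E}{\mathbb E}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}\newcommand{\cL}{\mathcal L}\newcommand{\cX}{\mathcal X}
\newcommand{\SL}{\operatorname{SL}}\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\no}[1]{\par\medskip\noindent #1.\ }
\newenvironment{stmt}[1]{\par\medskip\noindent{\scshape #1.}\ \itshape}{\par\medskip}

\title{Level spacings of inhomogeneous binary quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be a positive definite binary quadratic form and $\alpha\in\R^2$. We prove that the values $Q(\mathbf m-\alpha)$, $\mathbf m\in\Z^2$, are locally distributed like a Poisson process, in the sense of convergence in measure with respect to $(Q,\alpha)$. In particular the gaps between consecutive values are exponentially distributed. This establishes, in measure, the Berry--Tabor conjecture for two-dimensional flat tori with flux. The proof computes no correlation of the spectrum beyond the second. It uses the spectral gap of Hecke operators and a rigidity theorem for random hyperplane arrangements.
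\end{abstract}
\maketitle

\section{Introduction}

\no{1.1} Let $Q$ be a positive definite binary quadratic form of determinant one, and let $\alpha\in\R^2/\Z^2$. We arrange the numbers
\[
\pi\,Q(\mathbf m-\alpha),\qquad \mathbf m\in\Z^2,
\]
as a sequence $\lambda_1\le\lambda_2\le\cdots$. Its mean density is one. Up to a constant factor it is the spectrum of the Laplacian on a flat two-torus with Aharonov--Bohm flux $\alpha$.

\no{1.2} The geodesic flow of the torus is integrable, and so the conjecture of Berry and Tabor \cite{BT} predicts that, for typical parameters, the $\lambda_j$ are locally distributed like a Poisson process. Its best known consequence is the exponential law for the gaps $\lambda_{j+1}-\lambda_j$. Marklof \cite{Ma} confirmed the prediction for the pair correlation when $Q$ is the sum of two squares and $\alpha$ satisfies an explicit diophantine condition. No finite number of correlation functions determines the gap distribution, however. Our aim is to obtain the whole limit process.

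\no{1.3} We give the space of locally finite point configurations in $\R$ the vague topology, and write $\Theta$ for the Poisson process of intensity one. Convergence \emph{in measure} refers to any absolutely continuous probability measure on the four-dimensional space of parameters $(Q,\alpha)$.

\begin{stmt}{1.4. Theorem}
Let $h$ be a bounded Borel function of point configurations which is almost surely continuous at $\Theta$. Then
\[
\lim_{\lambda\to\infty}\frac1\lambda\int_0^\lambda h\big(\{\lambda_j-T\}_{j\ge1}\big)\,dT=\E\,h(\Theta)
\]
in measure.
\end{stmt}

\begin{stmt}{1.5. Corollary}
For all $k\ge1$ and $s_1,\dots,s_k>0$,
\[
\lim_{N\to\infty}\frac1N\#\{j\le N:\ \lambda_{j+i}-\lambda_{j+i-1}>s_i\ \ (i=1,\dots,k)\}=e^{-(s_1+\dots+s_k)}
\]
in measure.
\end{stmt}

\begin{stmt}{1.6. Corollary}
For almost every $(Q,\alpha)$ the gaps $\lambda_{j+1}-\lambda_j$ are dense in $[0,\infty)$. In particular they are unbounded.
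\end{stmt}

\no{1.7} \emph{Remark.} Both $Q$ and $\alpha$ have to vary. The theorem says nothing about a prescribed $Q$, as in \cite{CL,Ma}, or about $\alpha=0$. It gives no rate of convergence, and it gives almost everywhere convergence only along a subsequence. We make no claim about unbounded statistics such as the higher correlation functions.

\no{1.8} \emph{A brief review.} Poisson pair correlation was proved for almost all flat two-tori by Sarnak \cite{Sa}, and under diophantine conditions by Eskin, Margulis and Mozes \cite{EMM}. Margulis and Mohammadi \cite{MM} extended \cite{Ma} to general inhomogeneous forms. Rates are given in \cite{SV,LMW}, and three-dimensional boxes are treated in \cite{KMW}. VanderKam \cite{Va} obtained the $k$-point correlation for almost all tori of dimension at least $2k$. For two-tori without flux, Aistleitner, Blomer and Radziwi\l\l\ \cite{ABR} evaluated an averaged triple correlation and deduced the existence of gaps of $2.006$ times the mean. Cheng and Lebowitz \cite{CL} conjectured a Poisson law for randomly shifted thin annuli, and its first two moments were established in \cite{CLM}. Sinai \cite{Si} and Major \cite{Mj} proved a full Poisson law for lattice points near random curves. Their curves depend on infinitely many parameters and are not smooth.

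Our proof is closer to stochastic geometry. Davidson asked whether a stationary line process without parallel lines must be a mixture of Poisson processes; see \cite{HK} for his work and that of Krickeberg and Papangelou. Kallenberg \cite{Ka} found a counterexample built from a lattice. Theorem 2.2 below is a positive result of this type. Fr\k aczyk and Machado \cite{FM} study a related classification problem.

\section{The plan}

\no{2.1} Fix the prime $p=3$, and put $\T=\R/2\pi\Z$, $\B=\Q_p/\Z_p$,
\[
V=\T\times\Z_p,\qquad \Omega=V\times\R\times\B .
\]
We write $v=(\theta,a)$ and $P=(\theta,a,t,b)$. The measure $dP$ is the product of the Haar probability $dv$, Lebesgue measure and counting measure.

Let $W$ be the five-dimensional space of real trigonometric polynomials of degree at most two. Let $L\cong\B^2$ be the group of functions $l(a)=\beta a+c$ with $\beta,c\in\B$. The group $A_0=W\times L$ acts on $\Omega$ by the shears
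\[
(\theta,a,t,b)\mapsto(\theta,a,t+q(\theta),b+l(a)).
\]
Adjoining the translations of $a$ gives a group $A_1$. Adjoining also the rotations $r_\vartheta:\theta\mapsto\theta+\vartheta$ gives a group $A$.

If $\omega$ is a random measure on $\Omega$, defined on a probability space $(Y,\mu)$, its \emph{Campbell measure} is $\mu(dx)\,\omega_x(dP)$.

\begin{stmt}{2.2. Theorem}
Let $\omega$ be an $A$-invariant point process on $\Omega$. Assume that
\begin{itemize}
\item[(i)] its intensity is $dP$ and its second factorial moment measure is at most $dP\,dP'$;
\item[(ii)] its Campbell measure is ergodic under $A$.
\end{itemize}
Then the $t$-coordinates of the points with $b=0$ form a Poisson process of intensity one.
\end{stmt}

In Section 3 we attach to each $\lambda_j$ the direction of the corresponding lattice point and two $p$-adic coordinates. The limit processes then decompose into processes satisfying (i) and (ii).

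\no{2.3} Theorem 2.2 is proved by contradiction. A point $P$ defines the hyperplane $\{q:t+q(\theta)=0\}$ in $W$, and the real shears translate these hyperplanes. Any five hyperplanes with different directions can be moved independently of each other (Section 4). From this we deduce that a non-Poisson process has a factor whose space of self-joinings is locally compact (Section 5).

The Gleason--Yamabe theorem turns these joinings into a Lie group (Section 6). Hypothesis (ii) forces the group to act essentially by translations of a hyperplane arrangement in a larger space $E\supset W$ (Section 7). We then follow two nearby arrangements to ever larger scales, and find that they drift apart only by affine maps of $E$ (Section 8). There are too few such maps to account for a set of arrangements of positive probability (Section 9).

Section 8 is modelled on Ratner's shearing argument \cite{Ra}. Section 6 borrows from the theory of simple systems \cite{JR} and from the use of Lie models for approximate groups \cite{Hr}. The idea of letting a limit measure inherit $p$-adic structure is familiar from arithmetic quantum unique ergodicity \cite{Li}.

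\no{2.4} \emph{Conventions.} A \emph{system} is a measure preserving action on a standard probability space. We use point realizations of actions and strictly equivariant versions of maps \cite[App.~B]{Zi}. Two standard facts follow by taking ergodic components of relative products: countably many ergodic extensions of a system have a common ergodic extension, and ergodic joinings of factors lift to ergodic joinings. The symbol $\|\cdot\|$ denotes the $L^2$ norm.

\section{Affine lattices}

\no{3.1} Let $\cL_0=g\,\Z[1/p]^2\subset\R^2\times\Q_p^2$, with $g$ Haar distributed in
\[
\SL_2(\R\times\Q_p)/\SL_2(\Z[1/p]),
\]
and let $\cL$ be a uniformly distributed translate of $\cL_0$. The law of $\cL$ is invariant under affine maps of determinant one. Its intensity is Haar measure, and its Palm distribution at $y$ is the law of $y+\cL_0$. By Siegel's mean value formula, $\cL_0\setminus\{0\}$ also has Haar intensity. The real components of the points of $\cL\cap(\R^2\times\Z_p^2)$ form a Haar random affine lattice of covolume one in $\R^2$.

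Put
\[
\omega_T=\big\{(\arg x,\ a,\ \pi|x|^2-T,\ b+\Z_p):\ (x,(a,b))\in\cL,\ a\in\Z_p\big\},
\]
and let $\mu_T$ be its law. On $\{t>-T\}$ its first two factorial moment measures are $dP$ and $dP\,dP'$. Hence the $\mu_T$ are tight, and the set $\mathcal M$ of their limit points as $T\to\infty$ is compact.

\no{3.2} We use one deep arithmetic fact, a consequence of the known bounds towards the Ramanujan conjecture \cite{GJ,COU}. For every compact open subgroup $K\subset\SL_2(\Q_p)$ there is a function $\varepsilon_K$ on $\SL_2(\Q_p)$, tending to zero at infinity, such that
\begin{equation}\label{gap}
|\operatorname{Cov}(h(g\cL_0),h(\cL_0))|\le\varepsilon_K(g)\,\|h\|^2
\end{equation}
for all $K$-invariant $h\in L^2$. No smoothness is required at the real place.

\begin{stmt}{3.3. Proposition}
Every limit point of $\lambda^{-1}\int_0^\lambda\mu_T\,dT$, as $\lambda\to\infty$, is a mixture of laws which satisfy the hypotheses of Theorem 2.2.
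\end{stmt}

\begin{proof}
Let $A'\subset A$ be the subgroup obtained by allowing only $q\in W$ of mean zero. It is transitive on $\Omega$. Each $\mu_T$ is invariant under $V$ and $L$. The real affine map
\[
x\mapsto\exp(M/T)\,x+y/\sqrt T\qquad(\operatorname{tr}M=0)
\]
changes $\theta$ by $o(1)$ and $t$ by $q(\theta)+o(1)$, locally uniformly on $\Omega$. Every $q\in W$ of mean zero arises in this way. So each $\mu\in\mathcal M$ is $A'$-invariant, and it satisfies (i).

Let $\mu_T\to\mu$. Along a subsequence the Palm distributions of $\omega_T$ at the origin of $\Omega$ converge to a law $\mu^0$. By the approximate invariance just described, the Palm distributions at the other points converge to the $A'$-translates of $\mu^0$. These are therefore the Palm distributions of $\mu$.

Let $h$ be a bounded continuous function which depends only on the points in a compact set, and on their $a$-coordinates only modulo some $p^k$. As a function of $\cL_0$ it is invariant under a subgroup $K$ which does not depend on $T$. The shear $l(a)=\beta a$ acts on $\cL_0$ by a unipotent matrix. Thus \eqref{gap} passes to the limit and shows that $\mu^0$ is mixing under these shears. Hence the Campbell measure of $\mu$ is $A'$-ergodic.

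Increasing $T$ translates $t$. So every limit point in the proposition is a mixture of barycentres $\int\mu\,d\mathsf m(\mu)$, where $\mathsf m$ is a probability measure on $\mathcal M$ which is invariant and ergodic under translations of $t$. Such a barycentre is $A$-invariant and satisfies (i). An $A$-invariant set is null or conull for the Campbell measure of each $\mu\in\mathcal M$. Which alternative holds is a translation invariant property of $\mu$, and (ii) follows.
\end{proof}

\section{Waves}

\no{4.1} Let $X$ be an $A_0$-system, and let $\cI$ be the $\sigma$-algebra of $W$-invariant sets. A \emph{wave} is a random finite signed measure $\zeta$ on $V$ which, along almost every orbit, has the form
\[
\zeta_{(q,l)x}(dv)=z_x\big(v,q(\theta),l(a)\big)\,\sigma_x(dv)\qquad((q,l)\in A_0)
\]
for some measure $\sigma_x$ and Borel function $z_x$. We write $\zeta_v=\zeta(\{v\})$ and $\bar\zeta=\E[\zeta\mid\cI]$.

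The basic example is the projection to $V$ of $f\eta$, where $\eta$ is an equivariant random measure on $\Omega$ and $f$ is a test function. Sums and positive parts of waves are waves. So are the measures obtained by applying a function to the atoms at $v$ of several waves.

\begin{stmt}{4.2. Lemma}
Let $\zeta,\zeta_1,\dots,\zeta_r$ be nonnegative integrable waves.
\begin{itemize}
\item[(a)] $\bar\zeta$ is the ergodic average of $\zeta$ under translations of $t$. We have
\[
\E[\zeta_1\otimes\dots\otimes\zeta_r\mid\cI]=\bar\zeta_1\otimes\dots\otimes\bar\zeta_r
\]
on the set of tuples for which the forms $q\mapsto q(\theta_i)$ are linearly independent. For $r\le5$ these are the tuples with distinct $\theta_i$.
\item[(b)] If $\bar\zeta\le C\,dv$, then $\bar\zeta$ is $A_0$-invariant.
\end{itemize}
\end{stmt}

\begin{proof}
(a) This goes back to Davidson and Krickeberg \cite{HK}. Take continuous $\psi_i\ge0$ such that the support of $\psi_1\otimes\dots\otimes\psi_r$ contains only independent tuples. Average $\prod\zeta_i(\psi_i)$ over $q\in W$ against $K^{-5}\chi(q/K)$, where $\chi$ is a smooth probability density of compact support. The result is
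\[
\int h(v_1,\dots,v_r;t_1/K,\dots,t_r/K)\prod_i\psi_i(v_i)\,K^{-1}z_i(v_i,t_i,0)\,\sigma_i(dv_i)\,dt_i .
\]
Here $h$ is continuous, has compact support, and is a probability density in its last $r$ variables. By Birkhoff's theorem for the translations of $t$, the integral converges almost surely to the product of the $t$-averages of the $\zeta_i(\psi_i)$. By Wiener's ergodic theorem the limit is $\E[\prod\zeta_i(\psi_i)\mid\cI]$. The case $r=1$ gives the first assertion.

(b) Put $L_a=\{l:l(a)=0\}$. The measures $\bar\zeta\circ l$ and $\bar\zeta$ agree on $\{l(a)=0\}$. So for almost every $v=(\theta,a)$ the density of $\bar\zeta$ at $v$ is an $L_a$-invariant element of $L^2(X)$. If $a\ne a'$ then $L_a+L_{a'}=L$, and so these elements are orthogonal once their $L$-invariant parts are subtracted. Since $L^2(X)$ is separable, almost all of them are $L$-invariant.
\end{proof}

The same proof of (a) applies when $W$ is replaced by a larger vector space $E$, and $\theta$ by a point of a compact set of linear forms on $E$ which extend the forms $q\mapsto q(\theta)$.

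\no{4.3} From now until 9.2, $\omega$ satisfies the hypotheses of Theorem 2.2, and $Y$ is its configuration space. The system $Y$ is ergodic under $A_1$. Indeed, suppose $\varphi$ is $A_1$-invariant and $\varphi\circ r_\vartheta=e^{ik\vartheta}\varphi$. Then $\varphi(x)e^{-ik\theta}$ is constant by (ii), and by (i) the points of $\omega$ have infinitely many different $\theta$. So $\varphi$ is constant.

Fix $f(P)=f_0(t)1_{\{b=0\}}$, where $f_0$ is continuous, has compact support, and satisfies $0\le f_0\le\frac12$.

A \emph{shadow} on an ergodic $A$-system $X$ is the conditional expectation $\eta=\E[\omega\mid X]$ in some joining of $Y$ and $X$. Equivalently, it is the image of $\omega$ under an equivariant Markov operator. Its wave $\zeta$ is the projection of $f\eta$.

By (i), the points of $\omega$ have distinct $\theta$, and its $t$-averages are deterministic. Hence a shadow gives mass at most one to each fibre $\{\theta=\text{const}\}$, and
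\[
\zeta_v\le\tfrac12,\qquad\bar\zeta=\Big(\int f\Big)\,dv .
\]

For two shadows on $X$ we have almost surely
\begin{equation}\label{same}
(\eta\otimes\eta')\{\theta=\theta',\ a\ne a'\}=0 .
\end{equation}
To see this, restrict $\E[\eta\otimes\eta']$ to $\{\theta=\theta',\ 0\le t\le1,\ b=0\}$. This measure is finite. The distribution of $(a'-a,b'-b)$ under it is invariant under adding $\beta(a'-a)$ to the second coordinate, and the orbits are infinite when $a\neq a'$.

Lemma 4.2 and \eqref{same} give, for the waves of any two shadows,
\begin{equation}\label{iso}
\operatorname{Cov}\big(\eta(f),\eta'(f)\big)=\E\sum_v\zeta_v\zeta'_v .
\end{equation}
Thus $\eta(f)-\int f\mapsto(\zeta_v)_v$ extends to a linear isometry into the Hilbert space of random square-summable functions on $V$. In particular, weak convergence of $\eta(f)$ implies weak convergence of the atoms.

\section{A locally compact factor}

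\no{5.1} For a shadow $\eta$ put
\[
G(\eta)=e^{-\eta(f)}\prod_v(1-\zeta_v)e^{\zeta_v}\in[0,1],\qquad\Phi(\eta)=\E\,G(\eta).
\]
Then $\Phi(\omega)=\E\prod_{P\in\omega}(1-f(P))$. If $\eta(f)$ is constant, then $\Phi(\eta)=e^{-\int f}$ by \eqref{iso}. Theorem 2.2 is equivalent to the equality of these two numbers for all $f_0$. \emph{We assume from now on that}
\begin{equation}\label{assume}
\Phi(\omega)\ne e^{-\int f}.
\end{equation}

\no{5.2} Let $\eta^0,\eta^1$ be shadows on the same ergodic $A$-system, and put $\kappa=\|\eta^1(f)-\eta^0(f)\|$. For $0\le u\le1$ let $\eta^u=(1-u)\eta^0+u\eta^1$ and $g(u)=G(\eta^u)$, and define the wave
\[
\epsilon^u(dv)=\frac{(\zeta^1-\zeta^0)(dv)}{1-\zeta^u_v}.
\]
Let $e_k(\epsilon)$ be the mass which $\epsilon^{\otimes k}$ gives to the tuples of distinct points. Differentiation shows that
\[
g^{(k)}(u)=(-1)^kg(u)\,e_k(\epsilon^u)\qquad(k=1,2,3).
\]

Let $\epsilon,\epsilon'$ be two waves of this kind. Put $c_1=\E e_1(\epsilon)$, $c_1'=\E e_1(\epsilon')$, $c_2=\E\sum\epsilon_v^2$ and $c=\E\sum\epsilon_v\epsilon'_v$. The corresponding conditional expectations given $\cI$ are $A$-invariant by Lemma 4.2(b), and so they equal these constants. Sorting tuples by their coincidences and applying Lemma 4.2(a) and \eqref{same}, we find
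\begin{gather}
\E e_1^2=c_1^2+c_2,\qquad\E\sum_v\epsilon_v^2(e_1-\epsilon_v)^2=c_2(c_1^2+c_2),\notag\\
\E\,e_2(\epsilon)e_2(\epsilon')=c_1^2c_1'^2+4c_1c_1'c+2c^2.\label{e2}
\end{gather}

For $\epsilon=\epsilon^u$, equation \eqref{iso} gives $c_2\le4\kappa^2$ and
\[
|c_1|=\Big|\E\sum_v\frac{\zeta_v^u(\zeta^1_v-\zeta^0_v)}{1-\zeta^u_v}\Big|\ll\kappa .
\]
The implied constants in this section depend only on $f$. Since $e_3=e_1e_2-2\sum_v\epsilon_v^2(e_1-\epsilon_v)$, the Cauchy--Schwarz inequality yields $\E|e_3|\ll\kappa^3$. Therefore
\begin{equation}\label{taylor}
|\Phi(\eta^1)-\Phi(\eta^0)|\ll\kappa,\qquad\E\,|g'(1)-g'(0)-g''(0)|\ll\kappa^3 .
\end{equation}

For an $A$-factor $Z$ of $Y$ we write $F_Z=\E[\omega(f)\mid Z]$ and $\Phi_Z=\Phi(\E[\omega\mid Z])$.

\begin{stmt}{5.3. Lemma}
Let $X$ be an ergodic $A$-system, and let $U_i:L^2(Z)\to L^2(X)$ be induced by factor maps. Suppose $U_i\to U$ weakly, and put $\kappa^2=\|F_Z\|^2-\|UF_Z\|^2$. Let $Z'$ be the factor of $Z$ formed by the functions fixed by $J=U^*U$. Then
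\[
|\Phi_Z-\Phi_{Z'}|\le C_f\,\kappa\,\big(\|F_Z\|^2-\|F_{Z'}\|^2\big).
\]
\end{stmt}

\begin{proof}
The operator $J$ is Markov and equivariant, and $0\le J\le1$. Consider the shadows $\eta_s=e^{-s(1-J)}\E[\omega\mid Z]$, and put $\kappa_s^2=\langle(1-J)\eta_s(f),\eta_s(f)\rangle$. By the spectral theorem,
\[
\kappa_s\le\kappa,\qquad\frac d{ds}\|\eta_s(f)\|^2=-2\kappa_s^2,\qquad\lim_{s\to\infty}\eta_s(f)=F_{Z'}.
\]
In view of \eqref{taylor} it suffices to prove that $|\frac d{ds}\Phi(\eta_s)|\ll\kappa_s^3$.

Fix $s$ and write $\eta=\eta_s$. Then
\[
\frac d{ds}\Phi(\eta_s)=\E\int_V\frac{G(\eta)}{1-\zeta_v}\,(\zeta-J\zeta)(dv).
\]
By \eqref{iso} this is the limit of the same expression with $U_i^*U$ in place of $J$. It therefore equals $-\lim_i\E g_i'(1)$, where $g_i$ is defined as in 5.2 from $\eta^0=U\eta$ and $\eta^1=U_i\eta$. The difference $U_i\eta(f)-U\eta(f)$ tends weakly to zero, and its norm tends to $\kappa_s$.

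Let $\epsilon_i$ be the corresponding wave at $u=0$. Neither its denominator nor $g_i(0)=G(U\eta)$ depends on $i$. Weak convergence therefore gives
\[
\E g_i'(0)\to0,\qquad\E e_1(\epsilon_i)\to0,\qquad\lim_{k\to\infty}\E\sum_v\epsilon_{i,v}\epsilon_{k,v}=0\quad\text{for each }i.
\]
By \eqref{e2}, the sequence $e_2(\epsilon_k)$ is bounded in $L^2$ and asymptotically orthogonal to each of its members. So it tends weakly to zero, and $\E g_i''(0)\to0$. The second bound in \eqref{taylor} completes the proof.
\end{proof}

A \emph{copy} of $F\in L^2(Y)$ in an $A_1$-system $X$ is a function $F'\in L^2(X)$ whose $A_1$-translates have the same joint law as those of $F$.

\begin{stmt}{5.4. Proposition}
There are $\kappa>0$ and an $A$-factor $Z$ of $Y$ such that $F=F_Z$ is not constant, the translates of $F$ generate $Z$, and the following holds. In every ergodic $A_1$-system, the copies of $F$ at distance at most $\kappa$ from a given copy form a compact subset of $L^2$.
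\end{stmt}

\begin{proof}
Choose $\kappa>0$ with $C_f\kappa\|\omega(f)\|^2<|\Phi(\omega)-e^{-\int f}|$. Consider the factors $Z$ for which
\[
|\Phi_Z-\Phi(\omega)|\le C_f\,\kappa\,(\|\omega(f)\|^2-\|F_Z\|^2).
\]
This class contains $Y$. It is closed under decreasing limits, by martingale convergence and \eqref{taylor}. For its members $F_Z$ is not constant.

Choose a decreasing sequence in the class such that $Z_{n+1}$ minimizes $\|F_Z\|$, to within $1/n$, among the members contained in $Z_n$. The limit $Z$ contains no member with smaller $\|F_Z\|$. We replace $Z$ by the factor generated by $F=F_Z$. This changes neither $F$ nor $\Phi_Z$.

Since $F$ is rotation invariant, its copies in an ergodic $A_1$-system $X$ correspond to $A$-factor maps from the induced system $\T\times X$ to $Z$. Take a sequence of copies $U_iF$ within $\kappa$ of a given one, and pass to a subsequence with $U_i\to U$ weakly. Then
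\[
\|F\|^2-\|UF\|^2=\lim\|U_iF-UF\|^2\le\kappa^2 .
\]
By Lemma 5.3 the factor $Z'$ belongs to our class. Hence $F_{Z'}=F$, so that $JF=F$ and $U_iF\to UF$ in norm. A norm limit of copies is a copy.
\end{proof}

\no{5.5} Let $Z$ be any $A$-factor of $Y$ with $F_Z$ not constant. We describe $\eta=\E[\omega\mid Z]$. By \eqref{iso} it charges some fibres $\{v\}\times\R\times\B$. Its Campbell measure is a factor of that of $\omega$, and so is ergodic. The restriction of $\eta$ to the fibre through $P$, taken up to translation, is an invariant function of $(x,P)$. It is therefore constant. Hence
\[
\eta=\xi*\nu,
\]
where $\nu$ is a fixed finite measure on $\R\times\B$ and $\xi$ is an equivariant point process.

The coordinate $b$ of a point of $\xi$ is defined only modulo the stabilizer of $\nu$, which is a finite subgroup of $\B$. The quotient is isomorphic to $\B$, and $L$ still acts as the full group of affine shears, so we keep the notation.

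The process $\xi$ has the following properties. Its points have distinct $\theta$, by \eqref{same}. Its $t$-averages equal $\rho\,dP$ for a constant $\rho$. Its Campbell measure is ergodic. Finally $F_Z=\xi(f_1)$ with $f_1\in L^1\cap L^2(\R\times\B)$.

The proofs of \eqref{same} and \eqref{iso} apply to any $A_0$-joining of $\xi$ with itself, and to any test function. In particular no nonzero $q\in W$ fixes $F_Z$.

\section{The symmetry group}

\no{6.1} An automorphism $g$ of the measure space of an $A_1$-system has \emph{twist} $\vartheta\in\T$ if $gag^{-1}=r_\vartheta ar_\vartheta^{-1}$ for all $a\in A_1$. In our systems $W$ acts faithfully, so the twist is unique. A subscript $0$ denotes the subgroup of elements of twist zero.

\begin{stmt}{6.2. Proposition}
There are an ergodic $A_1$-system $X$, a nonconstant $F\in L^2(X)$, and a Lie group $\cV\supset W$ of twisted automorphisms of $X$, with the following properties. Let $\cU$ be the stabilizer of $F$, and $\cG$ the identity component of $\cV_0$.
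\begin{itemize}
\item[(i)] $\cU$ is compact, contains elements of every twist, and contains no nontrivial normal subgroup of $\cV$. Moreover $\cV=\cG\,\cU$.
\item[(ii)] $Z=X/\cU_0$, with the rotations induced by $\cU$, is an $A$-factor of $Y$, and $F=F_Z$.
\item[(iii)] Given a neighbourhood of $\cU$, every ergodic self-joining of $X$ for which $\|F\otimes1-1\otimes F\|$ is small enough is the graph of an element of $\cV_0$ in that neighbourhood.
\end{itemize}
\end{stmt}

\no{6.3} \emph{Proof.}

\no{6.3.1} Start with $Z$, $F$ and $\kappa$ from Proposition 5.4. All extensions below are ergodic $A_1$-systems.

Given a copy $F'$ and an integer $k$, the size of a $1/k$-separated set of copies within $\kappa/2$ of $F'$ is bounded over all extensions. Otherwise a common extension would contradict 5.4. Take a common extension in which these maxima are attained for all $k$. In any further extension, a copy within $\kappa/2$ of $F'$ is a limit of copies already present, and so is itself present.

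We do this for a countable dense set of copies, repeat the process, and take the inverse limit. Let $M$ be the set of copies which can be joined to $F$ by a finite chain of copies with steps shorter than $\kappa/4$. By construction $M$ does not grow in any further extension. Let $X$ be the factor generated by $M$. It has the same property.

\no{6.3.2} Let $\cV$ be the group of twisted automorphisms of $X$ which preserve $M$, with the strong operator topology. It contains $W$.

Suppose $\|F\circ g-F\|\le\kappa$. For each $F'\in M$, the functions $F'\circ g^{\pm1}$ then lie in a compact set independent of $g$, by 5.4 and induction on the length of a chain. Since $M$ generates $X$, these $g$ form a compact set. So $\cV$ is locally compact, and the stabilizer $\cU$ of $F$ is compact.

In an ergodic self-joining with $\|F\otimes1-1\otimes F\|<\kappa/4$ we have $M\otimes1=1\otimes M$. Such a joining is therefore the graph of an element of $\cV_0$. In particular the relative product of $X$ over $Z$ is a mixture of graphs of elements of $\cU_0$, whence $Z=X/\cU_0$.

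The same argument applies to an ergodic joining which lifts $r_\vartheta:Z\to Z$, the action on one side being twisted by $\vartheta$. It gives an element of $\cU$ of twist $\vartheta$.

\no{6.3.3} By the theorems of van Dantzig and Gleason--Yamabe \cite{MZ}, $\cU$ lies in an open subgroup $\cV'$ which has arbitrarily small compact normal subgroups $C$ with $\cV'/C$ a Lie group. Choose $\kappa_1<\kappa/4$ so small that the compact set
\[
\mathcal C=\{g:\|F\circ g-F\|\le\kappa_1\}
\]
lies in $\cV'$. Choose $C$ so small that it has twist zero, and that $F'=\int_CF\circ c\,dc$ is not constant and lies within $\kappa_1/4$ of $F$.

The stabilizer $\cU'$ of $F'$ satisfies $\cU C\subset\cU'\subset\mathcal C$. Thus $Z'=X/\cU_0'$ is an $A$-factor of $Z$, and $F'=F_{Z'}$. If $\|F'\otimes1-1\otimes F'\|$ is small in an ergodic self-joining, that joining is the graph of an element of $\mathcal C$. By compactness this element is close to $\cU'$.

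Let $\cV''$ be the open subgroup generated by $\cU'$ and the preimage of the identity component of $\cV'/C$. Let $C'\supset C$ be the largest normal subgroup of $\cV''$ contained in $\cU'$. Commutators of $C'$ with $W$ lie in $W\cap\cU'$, which is trivial by 5.5. So $C'$ has twist zero. The triple $X/C'$, $F'$, $\cV''/C'$ has the required properties. \qed

\section{A simple hyperplane process}

\no{7.1} Let $\xi$ be the process which 5.5 associates with the factor $Z$ of Proposition 6.2. Equip
\[
\hat X=\{(x,P):x\in X,\ P\in\xi(x)\}
\]
with the Campbell measure. Both $A_1$ and $\cU$ act on $\hat X$. By 5.5 and 6.2(ii),
\begin{equation}\label{erg}
\text{a function on $\hat X$ which is invariant under $A_1$ and $\cU$ is constant.}
\end{equation}

\begin{stmt}{7.2. Lemma}
For every $g\in\cG$ and almost every $(x,P)\in\hat X$, the configuration $\xi(gx)$ has a point with the same $(\theta,a,b)$ as $P$. Write its $t$-coordinate as $t+c_g(x,P)$. Then $g\mapsto c_g$ is a smooth map into $L^\infty(\hat X)$.
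\end{stmt}

\begin{proof}
Give $\cG$ a right-invariant Riemannian metric which is invariant under conjugation by $\cU$, and let $B_r$ be the ball about the identity. Let $S=S(x,P)$ be the set of $g$ for which such a point exists.

By \eqref{erg}, the density of $S$ in $B_r$ is a constant $d_r$. By \eqref{iso} and strong continuity, as $g\to1$ the proportion of points with $g\in S$ tends to one, and $c_g$ tends to zero in measure. So $d_r\to1$ as $r\to0$.

Replacing $x$ by $gx$, we see that $S$ has density $d_r$ in $B_rg$ for almost all $g\in S$ and all rational $r$. By continuity this holds for all $g$ in the essential support of $S$. If that support were not all of the connected group $\cG$, a small ball in its complement would touch it. At the point of contact the density would be at most $\frac12+o(1)$, a contradiction.

Hence $S$ is conull, by Lebesgue's density theorem. The first assertion thus holds for almost all $g$, and by taking products for all $g$. So $\cG$ acts on $\hat X$, and $c_{hg}=c_h\circ g+c_g$.

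Given $\varepsilon>0$, the proportion of $h\in B_r$ with $|c_h|\le\varepsilon$ is constant by \eqref{erg}, and it exceeds $0.9$ for small $r$. If $g$ is close to the identity, $B_rg$ nearly coincides with $B_r$, and the cocycle identity gives $\|c_g\|_\infty\le2\varepsilon$.

Finally let $k$ be a smooth, compactly supported probability measure on $\cG$ which is invariant under conjugation by $\cU$. By \eqref{erg}, $\int c_h\,dk(h)$ is constant. Therefore $c_g=\int c_{hg}\,dk(h)-\text{const}$, which is smooth in $g$.
\end{proof}

\no{7.3} The functions $c_g$ are $A_1$-invariant. We regard them as functions on the space $\mathcal T$ of $A_1$-ergodic components of $\hat X$. The normalized intensity of points is a probability measure on $\mathcal T$, and $\cV$ preserves it. By \eqref{erg} the compact group $\cU$ acts ergodically on $\mathcal T$, so we may assume that it acts transitively.

For $B$ in the Lie algebra $\mathfrak g$ of $\cG$, let $D_B$ be the corresponding skew-adjoint generator on $L^2(\mathcal T)$, and put $s_B=\frac d{d\tau}c_{\exp\tau B}|_{\tau=0}$. These are smooth vectors, and
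\[
D_Bs_{B'}-D_{B'}s_B=s_{[B',B]} .
\]

Call a subalgebra $\mathfrak h\subset\mathfrak g$ \emph{invariant} if it is $\Ad\cV$-invariant. If $s_B=0$, then $\exp\R B$ fixes $\xi$ and hence $F$. So by 6.2(i) an invariant subalgebra on which $s$ vanishes is zero. For an orthonormal basis $(B_i)$ of an invariant subalgebra we have
\begin{equation}\label{harm}
\sum_iD_{B_i}s_{B_i}=0,
\end{equation}
because the left-hand side is $\cU$-invariant and has mean zero.

\begin{stmt}{7.4. Lemma}
Let $E$ be maximal among the invariant abelian subalgebras containing $W$. Then $c_{\exp B}=s_B$ for $B\in E$, the map $s$ is injective on $E$, and $E$ is its own centralizer in $\mathfrak g$.
\end{stmt}

\begin{proof}
For an orthonormal basis of $E$ we have $D_is_j=D_js_i$. So \eqref{harm} gives $\sum_iD_i^2s_j=0$, and hence $D_is_j=0$. This proves the first claim.

If $B\in E$ and $s_B=0$, then $\tau s_{\Ad(g)B}=c_{g\exp(\tau B)g^{-1}}$ is bounded in $\tau$. Thus the kernel of $s$ in $E$ is invariant, and so it is zero.

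Let $\mathfrak c$ be the centralizer of $E$. Suppose $\mathfrak c/E$ is not semisimple. The last nonzero derived algebra of its radical lifts to an invariant subalgebra $\mathfrak h\supsetneq E$ of $\mathfrak c$ with $[\mathfrak h,\mathfrak h]\subset E$. For $B\in\mathfrak h$ and $C\in E$, the vector $D_Bs_C=D_Cs_B$ lies in both the kernel and the range of $D_C$, so it vanishes. Taking $C=[B',B]$ with $B'\in\mathfrak h$, we get
\[
\|s_C\|^2=\langle s_C,D_Bs_{B'}-D_{B'}s_B\rangle=0 .
\]
Thus $\mathfrak h$ is abelian, contrary to maximality. Therefore $\mathfrak c=E\oplus\mathfrak s$, where $\mathfrak s=[\mathfrak c,\mathfrak c]$ is semisimple and invariant. It remains to show that $s$ vanishes on $\mathfrak s$.

On the product of the compact simple factors, $g\mapsto c_g$ is harmonic by \eqref{harm}, and hence zero.

Let $\mathfrak s_1$ be a noncompact simple factor, and let $\mathfrak h$ now be the Lie algebra of the stabilizer in $\cV$ of a random point of $\mathcal T$. Its law is an invariant probability measure on a Grassmannian. Furstenberg's form of the Borel density theorem \cite{Fu} says that such a measure is carried by the fixed points of $\exp\mathfrak s_1$. So $[\mathfrak s_1,\mathfrak h]\subset\mathfrak h$. Since $\cU$ is compact and transitive, $\mathfrak h$ has nonzero projection to the direct factor $\mathfrak s_1$. It follows that $\mathfrak s_1\subset\mathfrak h$. Thus $\mathfrak s_1$ acts trivially on $\mathcal T$, and $s$ vanishes on $[\mathfrak s_1,\mathfrak s_1]=\mathfrak s_1$.
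\end{proof}

\no{7.5} Give $E$ a $\cU$-invariant inner product. Mark each point of $\xi$ with the vector $\gamma\in E$ defined by $s_B=\langle\gamma,B\rangle$. The marks lie on a single $\cU$-orbit $\Gamma$, which spans $E$. We scale the inner product so that $|\gamma|=1$.

The element $x\in E$ now acts by $t\mapsto t+\langle\gamma,x\rangle$. For $q\in W$ we have $\langle\gamma,q\rangle=q(\theta)$. In particular $\theta$ is a function of $\gamma$, and
\[
\langle\gamma,e\rangle=1\quad\text{on }\Gamma,
\]
where $e\in W$ is the constant function $1$.

Let $h_\Gamma$ be the number of components of $\Gamma$. Each component is an orbit of the identity component of $\cU$, and $\theta$ maps it onto $\T$. A polynomial which vanishes on a subset of positive measure of a component vanishes on that component.

From now on $\xi$ denotes the marked process, with points $P=(\gamma,a,t,b)$. We take its law to be a typical $E\times L$-ergodic component. By Lemma 4.2 its $t$-averages are almost surely
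\[
\rho\,m(d\gamma,da)\,dt\,db
\]
for a fixed probability measure $m$. The $\gamma$-marginal of $m$ is the invariant measure on $\Gamma$, and its $(\theta,a)$-marginal is $dv$.

\begin{stmt}{7.6. Proposition}
There is $\varepsilon_0>0$ with the following property. Let $(\xi,\xi')$ be an ergodic $E\times L$-self-joining. Suppose that, for all but a proportion $\varepsilon_0$ of the points of $\xi$, there is a point of $\xi'$ with the same $(\gamma,a,b)$ and $|t-t'|\le\varepsilon_0$. Then $\xi'$ is the translate of $\xi$ by a fixed $z\in E$.
\end{stmt}

\begin{proof}
Average the joining over the translations of $a$, and lift it to a self-joining of $X$ which is ergodic under the group generated by $E$ and $A_1$. By \eqref{iso}, $\|F\otimes1-1\otimes F\|$ is small when $\varepsilon_0$ is small. By 6.2(iii), a positive proportion of the $A_1$-ergodic components are graphs of elements $g\in\cV_0$. By ergodicity almost all of them are.

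The law of $g$ is invariant under conjugation by $\exp x$ for $x\in E$. This maps $g$ to $\exp(x-\Ad(g)x)\,g$. By Lemmas 7.2 and 7.4, $\exp$ is proper on $E$. Poincar\'e recurrence thus forces $g$ to centralize $E$. By ergodicity the joining is the graph of a single such $g$, and $g$ is close to $\cU$.

The centralizer of $E$ in $\cV_0$ has identity component $\exp E$. Hence $g=\exp(z)u$, where $u\in\cU_0$ centralizes $E$. Such a $u$ fixes the marked process.
\end{proof}

We may assume $\varepsilon_0<1/(2h_\Gamma)$. By compactness we then have $|z|\ll1$ whenever $|\langle\gamma,z\rangle|\le1$ on a set of measure $1-\varepsilon_0$.

\section{Shearing}

\no{8.1} We identify a point $P$ with the affine function $P(x)=t+\langle\gamma,x\rangle$ on $E$, and call $P$ \emph{active} at $l\in L$ if $b+l(a)=0$. We write $T_{x,l}$ for the action of $E\times L$, and $B_R$ for the ball of radius $R$ in $E$.

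Let $L_j$ be the subgroup of $L$ killed by $p^j$, and let $\xi^j$ consist of the points with $p^jb=0$. For $l\in L_j$ and $P\in\xi^j$ we rescale by $p^j$, obtaining $w\in(\Z/p^j\Z)^2$ from $l$ and $\tilde b\in\Z/p^j\Z$ from $b$. When taking limits we lift these to $\Z_p$. The \emph{colour} of $P$ is $(a\bmod p^j,\tilde b)$.

Thus $P$ is active on the line $\tilde b+w(a)\equiv0\pmod{p^j}$. Two lines of different colours share at most a third of their points.

\no{8.2} Let $\phi:E\times\Z_p^2\to E$ be affine in the first variable, with bounded measurable coefficients. We call $\phi$ \emph{admissible} if, for $m$-almost all $(\gamma,a)$, the function $\langle\gamma,\phi(x,w)\rangle$ depends on $w$ only through $w(a)$.

A character of $\Z_p^2$ of order $p^n$ is a function of $w(a)$ only for a set of $a$ of measure at most $p^{-n}$. If $p^n>h_\Gamma$, the corresponding Fourier coefficient of $\phi$ is therefore orthogonal to a set of positive measure in each component of $\Gamma$, and so it vanishes. Hence all admissible maps depend only on $w$ modulo a fixed power $p^k$. The defining property then holds on the whole support of $m$.

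For $j\ge k$ and $P'\in\xi'^j$ we may thus define
\[
(P'\circ\phi)(x)=P'(\phi(x,w)),
\]
where $w$ is any point at which $P'$ is active.

Given $\varepsilon>0$, we say that $\phi$ \emph{matches $\xi$ with $\xi'$ at scale $K$} if the following holds for all but a proportion $\varepsilon$ of the $P\in\xi^j$ with $|t|\le K$: there is $P'\in\xi'^j$ of the same colour such that
\[
|P'\circ\phi|\le\varepsilon\quad\text{on }\{P=0\}\cap B_{3K}.
\]

\begin{stmt}{8.3. Proposition}
There are $\varepsilon\in(0,\frac12)$, $\tau>0$ and a set $\cX$ of configurations of positive measure such that, for arbitrarily large $j$, the following holds for all sufficiently large $K$. Let $\xi,\xi'\in\cX$, and let $\phi$ be an admissible map with
\[
|\phi(x,w)-x|\le(K+|x|)/j
\]
which matches them at scale $K$. Then there is an admissible $z$, with $|z|\le1$ on $B_1\times\Z_p^2$, such that $\phi(x,w)-z(x/K,w)$ matches them at scale $(1+\tau)K$.
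\end{stmt}

\no{8.4} \emph{Proof.}

\no{8.4.1} \emph{The set $\cX$.} Call $P\in\xi^j$ \emph{crowded} if, for some dyadic $\vartheta\le\delta_j$ and some dyadic $R\ge1$, more than $\vartheta^{1/4}R$ other points of $\xi^j$ satisfy $|\theta-\theta'|\le\vartheta$ and $|t-t'|\le R$.

By Lemma 4.2 with $r\le3$, the number of these points has mean and variance $O_j(\vartheta R)$ under the Palm distribution. Chebyshev's inequality and summation over $\vartheta$ and $R$ show that the crowded points have intensity $O_j(\delta_j^{1/2})$.

We now use the ergodic theorems and Egorov's theorem. They allow us to choose $\delta_j\to0$, a set $\cX$ of positive measure, a subsequence of $j$, and numbers $K_j$ as large as we please, such that the following hold uniformly for $\xi\in\cX$.
\begin{itemize}
\item[(G1)] For fixed $j$ and $K\to\infty$, the points $(\gamma,a,t/K,b)$ of $\xi^j$, with weight $1/K$, converge vaguely to $\rho\,m\,ds\,db$.
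\item[(G2)] For $K\ge K_j$, at most $K/j$ points of $\xi^j$ with $|t|\le3K$ are crowded.
\item[(G3)] For $\chi\in C_c(E\times\Z_p^2)$, and for $h$ in a prescribed countable family of integrable functions,
\[
\frac1{|L_j|}\sum_{l\in L_j}\int_E\chi(y,w)\,h(T_{Ky,l}\xi)\,dy\to\E h\int\chi\qquad(j\to\infty,\ K\ge K_j).
\]
\end{itemize}
The family consists of a convergence determining class and the local counting functions used below.

\no{8.4.2} \emph{Limit objects.} The constants $\tau$ and $\varepsilon$ will be fixed in 8.4.4 and 8.4.5. Suppose the assertion fails along a sequence $j\to\infty$, with data $\xi,\xi',\phi$ and $K\ge K_j$ depending on $j$. We pass to subsequences freely.

Under $dy$ and the uniform measure on $L_j$, the distribution of
\[
\big(y,\ w,\ T_{Ky,l}\xi,\ T_{\phi(Ky,w),l}\xi'\big)
\]
converges to a measure $dy\,dw\,J_{y,w}$. Since the linear part of $\phi$ tends to the identity, (G3) shows that $J_{y,w}$ is an $E\times L$-self-joining of our process.

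A point $P\in\xi^j$ defines a rescaled hyperplane $\Pi=(\gamma,a,s,\tilde b)$, where $s=t/K$. We view it as the set
\[
\{(y,w):\ s+\langle\gamma,y\rangle=0,\ \tilde b+w(a)=0\},
\]
and write $d\Pi=m\,ds\,d\tilde b$. For an uncrowded $P'\in\xi'^j$ of the same colour, let $\Delta$ be the affine function $(P'\circ\phi)(Ky)$ restricted to $\Pi$.

For large $j$, each $P$ has at most one such $P'$ with $\Delta$ in a given bounded set. Indeed, two of them would differ by $O(1/K)$ in direction and by $O(1)$ in $t$. Hence the pairs $(\Pi,\Delta)$, with weight $1/(\rho Kp^j)$, converge vaguely to a measure
\[
\nu_\Pi(d\Delta)\,d\Pi,
\]
where each $\nu_\Pi$ has mass at most one.

Given $(y,w)$, choose $(\gamma,a)$ according to $m$, let $\Pi$ be the hyperplane through $(y,w)$ in that direction, and choose $\Delta$ according to $\nu_\Pi$. Let $\sigma_{y,w}$ be the resulting subprobability distribution of $(\gamma,\Delta(y))$.

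\no{8.4.3} \emph{Claim.} For almost all $(y,w)$ and almost every ergodic component of $J_{y,w}$, the following holds. Consider the pairs of points with equal $(\gamma,a,b)$. Then the distribution of $(\gamma,t'-t)$, per point of the first process, dominates $\sigma_{y,w}$.

To prove this, take continuous compactly supported $\psi,\chi\ge0$ with $\int\chi=1/\rho$. Put
\[
\Psi(y,w)=\sum\chi(P(Ky))\,\psi(\gamma,\Delta(y)).
\]
The sum is over the pairs of 8.4.2 which are active at $w$ and have $\Delta$ in a large bounded set, and $\Delta$ is extended to $E$ by orthogonal projection. Let $\Psi^R$ be the average of $\Psi$ over the ball of radius $R/K$ about $y$. As $j\to\infty$ it converges weakly to a function $\Psi_\infty$, and $\Psi_\infty$ increases to $\int\psi\,d\sigma_{y,w}$ as the bounded set grows.

Expand the integral of $(\Psi^R)^2$ against a cut-off function as a sum over two hyperplanes. Those with $|\gamma_1-\gamma_2|\ge\delta$ and $|a_1-a_2|_p\ge\delta$ meet transversally. Their contribution is the integral of a continuous kernel against the product of two empirical measures, so its limit is at most the corresponding integral of $\Psi_\infty^2$. The other terms are bounded by a fixed counting function of $T_{Ky,l}\xi$. By Lemma 4.2 its mean is $O(1/R)$ plus a quantity which tends to zero with $\delta$.

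By (G3), it follows that $\Psi^R\to\Psi_\infty$ in $L^2_{\rm loc}$ when first $j\to\infty$ and then $R\to\infty$. In the limit, every pair counted by $\Psi$ has equal $(\gamma,a,b)$ and $t'-t=\Delta(y)$. The claim now follows from the ergodic theorem for $J_{y,w}$.

Call $(y,w)$ \emph{good} if $\sigma_{y,w}$ gives mass at least $1-\varepsilon_0$ to displacements of size at most $\varepsilon_0$. At a good point, Proposition 7.6 shows that each component of $J_{y,w}$ is a translation by some $z$, and that $\sigma_{y,w}$ is carried by the graph of $\langle\gamma,z\rangle$. This determines $z$. So at almost every good point
\begin{equation}\label{graph}
J_{y,w}\text{ is the translation by a vector }z(y,w),\quad\text{and}\quad\Delta(y)=\langle\gamma,z(y,w)\rangle .
\end{equation}

\no{8.4.4} \emph{Half of each hyperplane is good.} Choose $\tau<\frac1{10}$ so that, for $|y|\le1+2\tau$, the directions with $|\langle\gamma,y\rangle|\ge1$ have measure at most $\varepsilon_0/2$. Put
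\[
u(\Pi)=1_{\{|s|<1\}}\big(1-\nu_\Pi\{|\Delta|\le\varepsilon\text{ on }B_3\}\big).
\]
The matching hypothesis and (G2) give $\int u\,d\Pi\le2\varepsilon$.

Fix a hyperplane $\Pi_0$ with $|s_0|\le1+\tau$, and choose $(y,w)$ uniformly on its part over $B_{1+2\tau}$. Suppose $|\gamma-\gamma_0|\ge\delta$ and $|a-a_0|_p\ge\delta$. Then the hyperplane through $(y,w)$ in direction $(\gamma,a)$ has coordinates $(s,\tilde b)$ with density $O_\delta(1)$. The remaining directions have small measure when $\delta$ is small.

So if first $\delta$ and then $\varepsilon$ are small enough, the mean over $\Pi_0$ of $\int u\,dm$ is at most $\varepsilon_0/4$. Hence $\int u\,dm\le\varepsilon_0/2$ on at least half of $\Pi_0$. These points are good, and they satisfy $|z|\ll\varepsilon$.

\no{8.4.5} \emph{All hyperplanes are matched.} We show that $\nu_\Pi$ has mass one for almost all $\Pi$ with $|s|\le1+\tau$.

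Choose $P$ at random, and then $(y,w)$ at random on its hyperplane as in 8.4.4. Fix a small $\delta>0$. On the good part found there, \eqref{graph} shows that with probability tending to one there is a point $P'\in\xi'^j$, active at $w$, with
\[
|\gamma-\gamma'|<\delta,\qquad a'\equiv a\pmod{p^k},\qquad|(P'\circ\phi)(Ky)|<1 .
\]
By (G2) we may assume that $P'$ is uncrowded. For a given $P$, all these $P'$ are composed with the same affine map, because their lines agree with that of $P$ modulo $p^k$.

Let $\vartheta$ be the angle between $P$ and $P'\circ\phi$. For a small constant $c>0$, the angles $\vartheta\ge c\delta_j$ are governed by (G1), provided $K_j$ is large enough. Their probability is at most a constant times the largest measure of a $\delta$-ball in $\Gamma$, plus $o(1)$.

Next consider a dyadic range of $\vartheta$ between $R/K$ and $c\delta_j$. The relevant $P'$ differ from each other by $O(\vartheta)$ in direction and by $O(K\vartheta)$ in $t$. Being uncrowded, they number $O(1+K\vartheta^{5/4})$. Each of them serves a proportion $O(1/(K\vartheta))$ of the hyperplane. Summing over the ranges gives probability
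\[
O\big(R^{-1}+\delta_j^{1/4}\big).
\]

Apart from an arbitrarily small probability we therefore have $\vartheta\le R/K$. Then $\Delta=O(R)$, and as in 8.4.2 the point $P'$ is determined by $P$. So for most $P$ one and the same $P'$ is active on nearly half, at least, of the line of $P$. Since this exceeds a third, $P'$ has the colour of $P$. This proves that $\nu_\Pi$ has mass one.

By \eqref{graph}, the affine function $\Delta$ is $O(\varepsilon)$ on half of the hyperplane, and hence on all of it over $B_4$. For small $\varepsilon$, almost every point of $B_{1+\tau}\times\Z_p^2$ is therefore good. So \eqref{graph} holds there, with $|z|\ll\varepsilon$.

\no{8.4.6} \emph{The map $z$ is affine in $y$.} Fix a typical $w$ and a component $\Gamma_0$ of $\Gamma$. Let $g$ be the linear part of $\phi(\cdot,w)$. For a matched pair,
\[
g^*\gamma'=(1+o(1))\gamma+K^{-1}\nabla\Delta .
\]
Let $H$ be a homogeneous polynomial which vanishes on $\Gamma_0$, and put $H_j=H\circ(g^*)^{-1}$. From $H(\gamma')=0$ we obtain
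\[
KH_j(\gamma)=-\langle\nabla H(\gamma),\nabla\Delta\rangle+o(1).
\]
The functions $KH_j|_{\Gamma_0}$ lie in a fixed finite-dimensional space, and they are bounded on asymptotically dense sets. So they converge along a subsequence. Therefore $\langle\nabla H(\gamma),\nabla\Delta\rangle$ does not depend on $s$. Note that $\nabla H(\gamma)\perp\gamma$.

Mollify $z(\cdot,w)$, and let $S_\gamma$ be the Hessian of $\langle\gamma,z\rangle$ at a fixed point. It is linear in $\gamma$. By \eqref{graph} its quadratic form vanishes on $\gamma^\perp$, and by the preceding paragraph $S_\gamma\nabla H(\gamma)=0$. Hence, for $\gamma\in\Gamma_0$,
\[
S_\gamma=\gamma\otimes\beta+\beta\otimes\gamma,\qquad\langle\beta,\nabla H(\gamma)\rangle=0,
\]
where $\beta=S_\gamma e-\frac12\langle S_\gamma e,e\rangle\gamma$.

Along the orbit of a circle subgroup of $\cU$, both $\gamma$ and $\beta$ are Laurent polynomials. The first identity persists for complex arguments, where it gives $|\beta||\gamma|\ll\|S_\gamma\|\ll|\gamma|$. By Liouville's theorem $\beta$ is constant on the orbit. Circle subgroups generate the identity component of $\cU$, so $\beta$ is constant on $\Gamma_0$.

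Taking $H$ linear shows that $\beta$ lies in the span $E_0$ of $\Gamma_0$. Now take
\[
H(\gamma)=|\gamma|^2-\langle\gamma,e\rangle^2 .
\]
This form is positive definite on a hyperplane of $E_0$ and has two independent null vectors, so it is nondegenerate on $E_0$. Since $\beta$ is $H$-orthogonal to $\Gamma_0$, we conclude that $\beta=0$. As $\Gamma$ spans $E$, the map $z(\cdot,w)$ is affine.

By \eqref{graph}, $z$ is admissible, and $|z|\le1$ on $B_1$ for small $\varepsilon$. Subtracting $z(x/K,w)$ from $\phi$ replaces $\Delta$ by $o(1)$ for all but a vanishing proportion of the $P$ with $|t|\le(1+\tau)K$. So the assertion holds for large $j$, contrary to 8.4.2. \qed

\section{The main theorem}

\begin{stmt}{9.1. Lemma}
Let $\Gamma_0$ be a component of $\Gamma$, of dimension $d$, and let its span $E_0$ have dimension $r$. Then the cone $\R\Gamma_0$ is a real algebraic set, and its stabilizer $G_0\subset\operatorname{GL}(E_0)$ satisfies $\dim G_0<rd$.
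\end{stmt}

\begin{proof}
Orbits of compact linear groups are real algebraic. The cone is defined by homogenizing the equations of $\Gamma_0$ with $\langle\gamma,e\rangle$, and adding the equation $|\gamma|^2=\langle\gamma,e\rangle^2$.

Restriction to $W$ maps $E_0$ onto a five-dimensional space, and it maps $\Gamma_0$ onto a curve. Thus $d\ge1$ and $r\ge d+4$. It is therefore enough to show that $\dim G_0\le(d+1)^2$.

The unipotent radical of $G_0$ fixes a point in every nonempty compact invariant subset of projective space. So it fixes a vector of $\Gamma_0$, and by transitivity it fixes all of them. Hence $G_0$ is reductive.

Let $\mathfrak k\oplus\mathfrak p$ be a Cartan decomposition of its Lie algebra, and let $n$ be its real rank. Then $\dim\mathfrak p\le\dim\mathfrak k+n$. A connected compact subgroup acts faithfully on the $d$-dimensional manifold of rays, so $\dim\mathfrak k\le d(d+1)/2$. A connected split torus acts freely at a generic vector of the cone, so $n\le d+1$. Adding these bounds gives $\dim G_0\le(d+1)^2$.
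\end{proof}

\no{9.2} \emph{Proof of Theorem 2.2.} We derive a contradiction from \eqref{assume}.

\no{9.2.1} Fix a large $j$ as in Proposition 8.3 and a large $R_0$, and put $R_n=(1+\tau)^nR_0$. The configuration space has a countable Borel partition such that the identity matches any two configurations of one cell at scale $R_0$. Let $\cX_1$ be the intersection of $\cX$ with a cell, chosen to have positive measure, and fix $\xi'\in\cX_1$.

Let $\xi\in\cX_1$. Iterating Proposition 8.3 gives maps $\phi_n$ which match $\xi$ with $\xi'$ at scale $R_n$. They satisfy
\[
|\phi_n(x,w)-x|\le n+O(|x|/R_0),
\]
so the hypothesis of the proposition persists. Their linear parts converge, with error $O(1/R_n)$.

There are a value of $b$ and a component $\Gamma_0$ such that, for infinitely many $n$, at least half of the corresponding points with $|t|\le R_n$ are matched. All points with this $b$ are active at a common $w$. Let $g$ be the limit of the linear parts of $\phi_n(\cdot,w)$.

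By (G1), $(g^*)^{-1}$ maps a subset of $\Gamma_0$ of positive measure into $\R\Gamma$. Since $g$ is close to the identity, the image lies in $\R\Gamma_0$. This cone is algebraic, so $(g^*)^{-1}$ maps all of it into itself. The induced map of the compact connected manifold of lines is an embedding, and is therefore onto. Thus $g^*|_{E_0}\in G_0$.

\no{9.2.2} Write $R=R_n$. Approximate $g^*|_{E_0}$ to within $1/R$ and $\phi_n(0,w)$ to within $1$. This leaves
\[
O\big(n^{\dim E}R^{\dim G_0}\big)
\]
possibilities. For each of them the matched points $(\gamma,t)$ of $\xi$ lie in a subset of $\Gamma_0\times\R$ which does not depend on $\xi$. This subset is a union of $O(R)$ boxes of measure $O(R^{-d})$, one for each relevant point of $\xi'$.

By Lemma 4.2(a) for the space $E$, the expected number of $r$-tuples of points of $\xi^j$ in this subset, with linearly independent $\gamma$, is $O(R^{r(1-d)})$. For the values of $n$ found in 9.2.1 there are $\gg R^r$ such tuples, because by (G1) only $o(R^r)$ tuples are dependent. By Markov's inequality and Lemma 9.1, the probability that this happens for some possibility is
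\[
O\big(n^{\dim E}R^{\dim G_0-rd}\big)=O\big(n^{\dim E}R_n^{-1}\big).
\]
This is summable in $n$. By the Borel--Cantelli lemma $\cX_1$ has measure zero, which is a contradiction. \qed

\no{9.3} \emph{Proof of Theorem 1.4.} Choose the affine lattice $g(\Z^2-\alpha)$ according to Haar measure, put $Q(x)=|gx|^2$, and choose $T$ uniformly in $[0,\lambda]$. The numbers $\lambda_j-T$ are distributed like the $t$-coordinates of the points of $\omega_T$ with $b=0$. By Proposition 3.3 and Theorem 2.2 they converge in law to $\Theta$.

Let $h_R$ be the average of $h$ over the translations by $[0,R]$. It is again almost surely continuous at $\Theta$. Therefore
\[
\limsup_{\lambda\to\infty}\E\,\Big|\frac1\lambda\int_0^\lambda h(\{\lambda_j-T\})\,dT-\E h(\Theta)\Big|\le\E\,|h_R(\Theta)-\E h(\Theta)| .
\]
The right-hand side tends to zero as $R\to\infty$, because $\Theta$ is ergodic. This is convergence in measure for Haar measure, and it implies the same for every absolutely continuous probability measure. \qed

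\no{9.4} \emph{Proof of the corollaries.} Let $h$ count the points in $[0,1)$ whose next $k$ gaps exceed $s_1,\dots,s_k$. This function is at most $1+1/s_1$, and it is almost surely continuous at $\Theta$. Its mean is $e^{-(s_1+\dots+s_k)}$. Since $\lambda_N\sim N$, Corollary 1.5 follows.

Take $k=1$ and pass to a subsequence of $N$ along which the convergence holds almost everywhere for all rational $s_1$. Then, for almost every $(Q,\alpha)$, every interval with positive rational endpoints contains a gap. This is Corollary 1.6. \qed

\end{document}
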